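# A short proof of the Ehrenpreis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Kahn and Marković that any two closed hyperbolic surfaces have nearly isometric finite covers. We replace their good pants homology and its randomization theory by one $L^1$ inequality: a function on closed geodesics that nearly sums to zero on the boundaries of pants is close to a cohomology class. Beyond textbook material, the proof uses only exponential mixing of the geodesic flow.

## 1. Introduction

All surfaces are oriented.

**Theorem A.** *Let $S,S'$ be closed connected hyperbolic surfaces and let $K>1$. There is an orientation-preserving $K$-bi-Lipschitz diffeomorphism from a finite cover of $S$ to a finite cover of $S'$.*

Such a map is $K^2$-quasiconformal, so this gives the conjecture of Ehrenpreis [E]. It also contains the main theorem of [KM2], their Theorem 1.1. That theorem says that, for large $R$, a finite cover of $S$ is $K$-quasiconformal to a finite cover of the orbifold $\mathrm{Orb}(R)=S(R)/\mathrm{Aut}\,S(R)$, where $S(R)$ is a certain surface of genus two. Taking $S'=S(R)$ gives this for every $R$.

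### Previous work

Bowen [B] proposed building covers from immersed pairs of pants. Kahn and Marković [KM1, KM2] proved the conjecture in three steps.

1. Pants with cuffs of length about $2R$ are almost evenly distributed along the two sides of each closed geodesic of that length.
2. A small change in the multiplicities of the pants makes the numbers on the two sides exactly equal.
3. Gluing the pants with twists close to $1$ gives a surface close to a cover of a model orbifold.

Step 2 is the main difficulty, and it occupies Sections 4–10 of [KM2]. There, elements of $\pi_1S$ are encoded as sums of closed geodesics. A sequence of identities (the square, itemization, $ADCB$ and rotation lemmas and the $XY$ theorem) shows that the encoding is additive modulo boundaries of pants. Long elements are then reduced recursively to generators, and a calculus of semirandom maps bounds the cost of each identity.

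Liu and Marković [LM] recast and extended the non-quantitative part of this theory in dimension three. Luo [L] proved the conjecture with polynomial bounds on the degrees of the covers, again using an encoding of the group and semirandom maps. I know of no earlier proof that avoids this machinery. For another treatment of the geometry in Step 3, see [Š].

### What is new

We keep the three-step plan and give a different, much shorter proof of Step 2.

Write $S=\Gamma\backslash\mathbb H^2$. A *curve* is an oriented closed geodesic, not necessarily primitive, or equivalently a nontrivial conjugacy class in $\Gamma$. The reverse of $\gamma$ is $\bar\gamma$, and $\bar\gamma\neq\gamma$. A real function $f$ on curves is *odd* if $f(\bar\gamma)=-f(\gamma)$.

A *pants in $S$* is a hyperbolic pair of pants $\Pi$ with geodesic boundary, together with an orientation-preserving local isometry to $S$, up to isomorphism. Orient its cuffs so that $\Pi$ lies on the left. They give curves $\gamma_0,\gamma_1,\gamma_2$, and we put $f(\partial\Pi)=\sum f(\gamma_i)$. A homomorphism $\varphi:\Gamma\to\mathbb R$ is an odd function with $\varphi(\partial\Pi)=0$.

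Fix $0<\varepsilon<1/100$. Writing $\ell$ for length, define the weights
$$w(\ell)=\max\Big(0,\,1-\frac{|\ell-2R|}{\varepsilon}\Big),\qquad w(\gamma)=w(\ell(\gamma)),\qquad W(\Pi)=w(\gamma_0)w(\gamma_1)w(\gamma_2).$$
Curves and pants of positive weight are *good*.

**Theorem B.** *There is $C=C(S,\varepsilon)$ such that for all large $R$ and every odd $f$, some homomorphism $\varphi:\Gamma\to\mathbb R$ satisfies*
$$\sum_\gamma w(\gamma)\,|f(\gamma)-\varphi(\gamma)|\ \le\ CR^2e^{-R}\sum_\Pi W(\Pi)\,|f(\partial\Pi)|.$$

This is a weighted dual form of the correction theorem of [KM2], and Step 2 follows from it by Hahn–Banach. Its proof, in Section 3, is the new part of this paper.

The idea is as follows. Cut a good curve into two halves. The pants relation shows that $f$ is nearly a sum of functions of the halves, provided the two cut points stay in small charts. On overlapping charts these functions differ by constants, which form a cocycle on a finite cover *independent of $R$*. The class of this cocycle gives $\varphi$. After subtracting $\varphi$, the functions patch to a single function on $T^1S$. It is nearly invariant under the geodesic and horocycle flows, and therefore nearly constant.

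Sections 2, 4 and 5 give short proofs of the remaining steps, so no result of the papers above is used. We do not recover Luo's degree bounds.

Several ideas are borrowed. Good pants, feet, third connections, the twist by $1$ with its linear bound on crossings, and the device in §3.6 come from [KM1, KM2]. Lemma 1 is Margulis's method of counting by mixing, in the form of [EM]. The argument of §3.4 is a quantitative version of Mautner's [Ma].

### Notation

Identify $G=\mathrm{PSL}_2(\mathbb R)$ with $T^1\mathbb H^2$, and $X=\Gamma\backslash G$ with $T^1S$. Normalize Haar measure so that $X$ has volume $1$. Right multiplication by
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}\qquad\text{and}\qquad \rho=\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}$$
gives the geodesic flow and the left quarter turn. Let $B_\delta$ be the open $\delta$-ball about $1$ for a left-invariant Riemannian metric on $G$.

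If $x=\Gamma\tilde x$ and $xg=x$ with $g\ne1$, let $[x;g]$ be the curve given by $\tilde xg\tilde x^{-1}\in\Gamma$. Thus $[x;g]=[xk;k^{-1}gk]$ for all $k\in G$.

In Sections 2–4, $S$ and $\varepsilon$ are fixed and $R$ is large. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $S$, on $\varepsilon$, and on parameters chosen from them. They never depend on $R$ or $f$. The constants in $O(\eta)$ are absolute.

**Exponential mixing** (Moore [Mo], Ratner [R]). *There is $q_0=q_0(S)>0$ such that for Lipschitz functions $\beta,\beta'$ on $X$, and $g=ka_tk'$ with $k,k'\in\mathrm{PSO}(2)$ and $t\geq0$,*
$$\Big|\int_X\beta(x)\beta'(xg)\,dx-\int_X\beta\int_X\beta'\Big|\lesssim e^{-q_0t}\,\|\beta\|_{\rm Lip}\|\beta'\|_{\rm Lip}.$$
Here $\|\cdot\|_{\rm Lip}$ is the supremum norm plus the Lipschitz constant.

## 2. Counting pants

For $r>0$ put
$$h(s,r,u)=a_s\rho a_r\rho a_u=\begin{pmatrix}e^{(s+u)/2}\sinh\frac r2& e^{(s-u)/2}\cosh\frac r2\\[2pt]-e^{(u-s)/2}\cosh\frac r2&-e^{-(s+u)/2}\sinh\frac r2\end{pmatrix}.$$
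These are coordinates on an open subset of $G$, in which Haar measure is $c_0\sinh r\,ds\,dr\,du$ for a constant $c_0>0$.

If $|s|,|u|\le4$ and $r\ge1$, the four entries have comparable size. Multiplying on either side by an element of a small ball $B_\eta$ therefore changes each entry by a factor $1+O(\eta)$. Hence
$$k\,h(s,r,u)\,k'=h\big(s+O(\eta),\,r+O(\eta),\,u+O(\eta)\big)\qquad(k,k'\in B_\eta).\tag{1}$$

**Lemma 1.** *There is $q>0$ such that for all $x,y\in X$ and all Lipschitz $\Phi$ supported in $\{|s|,|u|,|r-R|\le2\}$,*
$$\sum_{xh(s,r,u)=y}\Phi(s,r,u)=c_0\int\Phi\,\sinh r\,ds\,dr\,du+O\big(\|\Phi\|_{\rm Lip}\,e^{(1-q)R}\big).$$

*Proof.* Assume $\|\Phi\|_{\rm Lip}=1$, regard $\Phi$ as a function on $G$, and call the sum $N_\Phi(x,y)$. Let $Q=\{|s|,|u|,|r-R|\le3\}$, which has Haar measure $\asymp e^R$. For small $\delta$ put $\Phi_\pm=\Phi\pm C\delta1_Q$. If $C$ is a large constant, (1) gives
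$$N_{\Phi_-}(x',y')\le N_\Phi(x,y)\le N_{\Phi_+}(x',y')\qquad(x'\in xB_\delta,\ y'\in yB_\delta).$$
Take probability densities $\beta,\beta'$ supported in these two balls, with Lipschitz norms $O(\delta^{-4})$. Unfolding and mixing give
$$\begin{aligned}\iint N_{\Phi_\pm}(x',y')\beta(x')\beta'(y')\,dx'dy'&=\int_G\Phi_\pm(g)\int_X\beta(x')\beta'(x'g)\,dx'\,dg\\&=\int_G\Phi+O\big(\delta e^R+\delta^{-8}e^{(1-q_0)R}\big).\end{aligned}$$
Take $\delta=e^{-q_0R/9}$. ∎

### Coordinates for pants

The *seams* of a pair of pants are the shortest arcs joining distinct cuffs. Their six endpoints are the *feet*, and the two feet on a cuff bisect it. A *based* pants is one with a chosen foot.

A pants in $S$ has no nontrivial automorphism, because its automorphism group is finite and acts freely on a surface of Euler characteristic $-1$. So it can be based in exactly six ways.

In a based pants, consider the simple geodesic arc from the cuff of the chosen foot to itself, orthogonal at both ends. Let $r$ be its length. It cuts the cuff into two arcs whose midpoints are the feet. Let $\sigma$ be the length of the arc containing the chosen foot, and $\sigma'$ the length of the other. Let $v\in X$ be the initial tangent vector of the first arc. Then
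$$va_{\sigma+\sigma'}=v=va_\sigma\rho a_r\rho.\tag{2}$$
The cuffs are given by
$$\gamma_0=[v;a_{\sigma+\sigma'}],\qquad\bar\gamma_1=[v;a_\sigma\rho a_r\rho],\qquad\bar\gamma_2=[v;(\rho a_r\rho)^{-1}a_{\sigma'}].$$
By the right-angled pentagon formula, the last two have lengths $\ell_1,\ell_2$ with
$$\cosh\tfrac{\ell_1}2=\sinh\tfrac\sigma2\sinh\tfrac r2,\qquad\cosh\tfrac{\ell_2}2=\sinh\tfrac{\sigma'}2\sinh\tfrac r2.\tag{3}$$

Conversely, suppose that $v\in X$ and $\sigma,\sigma',r>0$ satisfy (2), and that (3) defines $\ell_1,\ell_2>0$. The abstract pants with cuff lengths $\sigma+\sigma',\ell_1,\ell_2$ has these values of $\sigma,\sigma',r$. Its fundamental group is generated by the two loops in (2). So its developing map, normalized by $v$, descends to a local isometry to $S$. Thus based pants correspond bijectively to such quadruples $(v,\sigma,\sigma',r)$.

### Feet

Let $\gamma$ have length $\ell$, and let $\ell_*$ be the length of the underlying primitive geodesic. Parametrize $\gamma$ by arclength and form the circle
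$$Z_\gamma=\mathbb R/(\ell_*\mathbb Z+\tfrac\ell2\mathbb Z).$$
The circle $Z_{\bar\gamma}$ is the same circle with the opposite orientation.

The two feet on a cuff that maps to $\gamma$ determine one point of $Z_\gamma$. Put mass $W(\Pi)$ at this point, for every pants $\Pi$ and every such cuff of $\Pi$. Call the resulting measure $\mu_\gamma$.

**Lemma 2.** *After decreasing $q$, the following hold for every good curve $\gamma$.*

*(a) There is $m_\gamma=m_{\bar\gamma}\asymp w(\gamma)e^R$ such that $\mu_\gamma(I)=m_\gamma\big(|I|+O(e^{-qR})\big)$ for every arc $I\subset Z_\gamma$. In particular $\mu_\gamma(Z_\gamma)\lesssim Re^R$.*

*(b) For fixed $\varepsilon'\in(0,\varepsilon)$, the curve $\gamma$ is a cuff of $\gtrsim e^R$ pants whose other two cuffs have lengths within $\varepsilon'$ of $2R$.*

*Proof.* Let $x\in X$ be tangent to $\gamma$. Consider based pants whose chosen cuff is $\gamma$ and whose tangent vector at the chosen foot is $xa_t$. For these, $v=xa_{t-\sigma/2}$ and $\sigma'=\ell-\sigma$, and (2) becomes
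$$(xa_{R/2})\,h(s,r,u)=xa_{-R/2},\qquad s=\tfrac{\sigma-R}2+t,\quad u=\tfrac{\sigma-R}2-t.$$
Note that $ds\,du=d\sigma\,dt$.

If the pants is good, dividing the two equations (3) gives $|\sigma-\sigma'|\le2\varepsilon$. Hence $|\sigma-R|\le2\varepsilon$ and $|r-R-\log4|\le4\varepsilon$. In this range
$$\ell_1=\sigma+r-\log4+o(1),\qquad\ell_2=\ell-\sigma+r-\log4+o(1),$$
and $\ell_1,\ell_2$ have bounded derivatives.

So Lemma 1 applies to $\Phi=\chi(t)w(\ell_1)w(\ell_2)$ for any Lipschitz $\chi$ supported in $[-1,1]$. The sum equals
$$M(\ell)\int\chi+O\big(\|\chi\|_{\rm Lip}e^{(1-q)R}\big),\qquad M(\ell)=c_0\iint w(\ell_1)w(\ell_2)\sinh r\,d\sigma\,dr\asymp e^R.$$
Approximate the indicator of an interval in $[-\frac12,\frac12]$ from above and below by functions $\chi$ of slope $e^{qR/2}$. Since $x$ is arbitrary, this proves (a) for $|I|\le1$, with error $O(e^{-qR/2})$. Here $m_\gamma=w(\gamma)M(\ell)$ if $\ell/\ell_*$ is odd. If $\ell/\ell_*$ is even, the two feet of a cuff give the same point of $X$, and $m_\gamma$ is half as large. Any arc is a union of $O(R)$ short arcs, so (a) follows.

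For (b), use the same count with $\varepsilon'$ in place of $\varepsilon$ in $w(\ell_1)w(\ell_2)$. Each pants is counted $O(1)$ times, because $\ell_*$ is bounded below. ∎

There are finitely many good curves, and the sums above are finite. So there are finitely many good pants.

### Third connections

For $p,p'\in X$ and $\eta>0$, let $H(p,p')$ be the set of $h=h(s,r,u)$ with
$$p'h=p,\qquad|s|,\ |u|,\ |r-R-\log4|\le\eta.$$
For fixed small $\eta$, Lemma 1 gives $|H(p,p')|\gtrsim e^R$.

**Lemma 3.** *Let $\eta$ be small in terms of $S$ and $\varepsilon$, let $R$ be large, and fix $p,p'\in X$. Suppose that $g,g'\in B_\eta a_RB_\eta$ satisfy $pg=p'$ and $p'g'=p$, and that $h\in H(p,p')$. Then there is a pants $\Pi=\Pi(g,g',h)$ with $W(\Pi)\ge\frac12$ such that, for every odd $f$,*
$$f(\partial\Pi)=f[p;gg']-f[p;gh]-f[p;h^{-1}g'].$$
*Each pants arises from at most six triples $(g,g',h)$.*

*Proof.* On the circle $\partial\mathbb H^2$, both $g$ and $g'$ map the complement of an $O(\eta)$-neighbourhood of $0$ into an $O(\eta)$-neighbourhood of $\infty$. So the repelling and attracting fixed points of $gg'$ are $k_1(0),k_1(\infty)$ for some $k_1\in B_{O(\eta)}$. Choose $k_2$ in the same way for $g'g$.

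Since $g$ conjugates $g'g$ to $gg'$, the element $k_1^{-1}gk_2$ fixes $0$ and $\infty$. It therefore equals $a_{R+O(\eta)}$, and the same is true of $k_2^{-1}g'k_1$. By (1), after multiplying $k_1$ and $k_2$ on the right by elements $a_{O(\eta)}$, we have
$$g=k_1a_\sigma k_2^{-1},\qquad g'=k_2a_{\sigma'}k_1^{-1},\qquad h=k_2\,\rho a_r\rho\,k_1^{-1},$$
with $\sigma,\sigma'=R+O(\eta)$ and $r=R+\log4+O(\eta)$.

Now $v=pk_1$ satisfies (2). The resulting based pants has the required cuffs, and by (3) their lengths are $2R+O(\eta)$. For small $\eta$ it determines $k_1$ and $k_2$, through $pk_1=v$ and $p'k_2=va_\sigma$. Hence it determines the triple. ∎

## 3. Proof of Theorem B

Put
$$\Delta=e^{-3R}\sum_\Pi W(\Pi)\,|f(\partial\Pi)|.$$
Subtracting a homomorphism from $f$ does not change $\Delta$. We must show that $\sum w(\gamma)|f(\gamma)|\lesssim R^2e^{2R}\Delta$ after such a subtraction.

### 3.1. Charts

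Fix $\eta$ as in Lemma 3, so small that $k\mapsto xk$ is injective on $B_{10\eta}$ for every $x\in X$. Choose finitely many points $p_i$ such that the balls $p_iB_{\eta/2}$ cover $X$, and let $U_i=p_iB_\eta$. For $\alpha=(i,j)$ put
$$\bar\alpha=(j,i),\qquad V_\alpha=U_i\times U_j,\qquad X_\alpha=\{x\in X:(x,xa_R)\in V_\alpha\}.$$
The finite cover $\{V_\alpha\}$ of $X\times X$ does not depend on $R$. Every intersection of its members is a product of open sets. So mixing gives, for indices that need not be distinct,
$$\operatorname{vol}(X_\alpha\cap X_\beta\cap X_\kappa)\gtrsim1\quad\text{whenever }V_\alpha\cap V_\beta\cap V_\kappa\ne\emptyset.\tag{4}$$

For $x\in X_\alpha$, write $x=p_ik$ and $xa_R=p_jk'$ with $k,k'\in B_\eta$, and set
$$g_\alpha(x)=ka_Rk'^{-1},\qquad\text{so that }p_i\,g_\alpha(x)=p_j.$$
This is the orbit segment from $x$ to $xa_R$, with its ends moved to $p_i$ and $p_j$.

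Let $D_\delta=\{b\in B_\delta:a_R^{-1}ba_R\in B_\delta\}$. This conjugation fixes the diagonal entries of $b$, multiplies the upper right entry by $e^{-R}$, and multiplies the lower left entry by $e^R$. So $\operatorname{vol}D_\delta\asymp e^{-R}$ for fixed small $\delta$. The definition of $g_\alpha$ gives two facts.

* **(i)** If $x,xb\in X_\alpha$ and $b\in D_\eta$, then $g_\alpha(xb)=g_\alpha(x)$. Indeed, $k$ and $k'$ are replaced by $kb$ and $k'a_R^{-1}ba_R$.
* **(ii)** If $g_\alpha(x')=g_\alpha(x)$, then $x'\in xD_{2\eta}$. So each level set of $g_\alpha$ has volume $\lesssim e^{-R}$.

For $(x,y)\in X_\alpha\times X_{\bar\alpha}$, the two segments close up to form the curve
$$\gamma(x,y)=[p_i;\,g_\alpha(x)g_{\bar\alpha}(y)]=\gamma(y,x).$$
This curve does not depend on $\alpha$. Indeed, it equals $[x;a_Rb\,a_Rb']$, where $b,b'$ are the unique elements of $B_{2\eta}$ with $xa_Rb=y$ and $ya_Rb'=x$.

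### 3.2. Splitting $f$ in each chart

For $x\in X_\alpha$ and $y\in X_{\bar\alpha}$, let $A_\alpha(x)$ and $A'_\alpha(y)$ be the averages over $h\in H(p_i,p_j)$ of
$$f[p_i;g_\alpha(x)h]\qquad\text{and}\qquad f[p_i;h^{-1}g_{\bar\alpha}(y)].$$
By Lemma 3 and (ii),
$$\iint_{X_\alpha\times X_{\bar\alpha}}\big|f(\gamma(x,y))-A_\alpha(x)-A'_\alpha(y)\big|\lesssim\frac{e^{-2R}}{|H(p_i,p_j)|}\sum_{g,g',h}\big|f(\partial\Pi(g,g',h))\big|\lesssim\Delta.$$
Put $F_\alpha=\frac12(A_\alpha+A'_{\bar\alpha})$. This is a function on $X_\alpha$ that depends only on $g_\alpha(x)$, so it takes finitely many values. Averaging the estimates for $\alpha$ and $\bar\alpha$ gives
$$\iint_{X_\alpha\times X_{\bar\alpha}}\big|f(\gamma(x,y))-F_\alpha(x)-F_{\bar\alpha}(y)\big|\,dx\,dy\lesssim\Delta.\tag{5}$$

### 3.3. The obstruction to patching is a homomorphism

Suppose $V_\alpha\cap V_\beta\neq\emptyset$. Write $X_{\alpha\beta}=X_\alpha\cap X_\beta$, and let $\psi_{\alpha\beta}$ be the mean of $F_\alpha-F_\beta$ on this set. Comparing (5) for $\alpha$ and for $\beta$ eliminates $f$:
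$$\iint_{X_{\alpha\beta}\times X_{\bar\alpha\bar\beta}}\big|(F_\alpha-F_\beta)(x)+(F_{\bar\alpha}-F_{\bar\beta})(y)\big|\,dx\,dy\lesssim\Delta.$$
The domain is a product, and both factors have volume $\gtrsim1$ by (4). Moving one or both integrals inside the absolute value gives
$$\int_{X_{\alpha\beta}}|F_\alpha-F_\beta+\psi_{\bar\alpha\bar\beta}|\lesssim\Delta\qquad\text{and}\qquad|\psi_{\alpha\beta}+\psi_{\bar\alpha\bar\beta}|\lesssim\Delta.$$
Therefore
$$\int_{X_{\alpha\beta}}|F_\alpha-F_\beta-\psi_{\alpha\beta}|\lesssim\Delta.\tag{6}$$
Restricting (6) to triple intersections and using (4), we see that $\psi$ satisfies the following equations up to errors $O(\Delta)$:
$$\psi_{\bar\alpha\bar\beta}=-\psi_{\alpha\beta},\qquad\psi_{\alpha\beta}+\psi_{\beta\kappa}=\psi_{\alpha\kappa}\quad\text{if }V_\alpha\cap V_\beta\cap V_\kappa\neq\emptyset.\tag{7}$$
This is a finite homogeneous linear system that does not depend on $R$. So $\psi$ is within $O(\Delta)$ of an exact solution. Replace $\psi$ by that solution. The estimate (6) still holds.

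Now $\psi$ is a Čech cocycle. Its class lies in
$$H^1(X\times X;\mathbb R)=H^1(X;\mathbb R)\oplus H^1(X;\mathbb R)$$
and changes sign when the factors are exchanged. The circle bundle $X\to S$ has nonzero Euler number, so $H^1(X;\mathbb R)=H^1(S;\mathbb R)=\operatorname{Hom}(\Gamma,\mathbb R)$. Thus the class of $\psi$ is $(\varphi,-\varphi)$ for a homomorphism $\varphi$.

To make this explicit, choose lifts $\tilde p_i\in G$. When $U_i$ meets $U_{i'}$, put $\omega_{ii'}=\tilde p_ik\tilde p_{i'}^{-1}\in\Gamma$, where $k\in B_{2\eta}$ and $p_ik=p_{i'}$. These are the transition elements of the covering $G\to X$, so the cocycle $\varphi(\omega_{ii'})$ represents $\varphi$. The first Čech cohomology of an open cover injects into that of the space, and the $V_\alpha$ are connected. Hence there are constants $c_\alpha$ with
$$\psi_{\alpha\beta}=\varphi(\omega_{ii'})-\varphi(\omega_{jj'})+c_\alpha-c_\beta,\qquad\alpha=(i,j),\ \beta=(i',j').$$
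By (7) we may replace $c_\alpha$ by $\frac12(c_\alpha-c_{\bar\alpha})$. So we may assume $c_{\bar\alpha}=-c_\alpha$.

Put $\omega_\alpha(x)=\tilde p_i\,g_\alpha(x)\,\tilde p_j^{-1}\in\Gamma$. Then $\gamma(x,y)$ is the conjugacy class of $\omega_\alpha(x)\omega_{\bar\alpha}(y)$, and $\omega_\alpha(x)=\omega_{ii'}\,\omega_\beta(x)\,\omega_{jj'}^{-1}$ on $X_{\alpha\beta}$. Make the replacements
$$f\ \to\ f-\varphi,\qquad F_\alpha\ \to\ F_\alpha-\varphi\circ\omega_\alpha-c_\alpha.$$
The integrand of (5) is unchanged, and $F_\alpha$ still depends only on $g_\alpha$. The estimate (6) becomes
$$\int_{X_{\alpha\beta}}|F_\alpha-F_\beta|\lesssim\Delta.$$

For each $x\in X$, let $\alpha(x)$ be the first pair $(i,j)$, in some fixed order, with $x\in p_iB_{\eta/2}$ and $xa_R\in p_jB_{\eta/2}$. Define $F(x)=F_{\alpha(x)}(x)$. Then
$$\sum_\alpha\int_{X_\alpha}|F-F_\alpha|\lesssim\Delta.\tag{8}$$

### 3.4. The patched function is nearly constant

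For $g\in G$ let $N(g)=\int_X|F(xg)-F(x)|\,dx$. Then $N(gg')\le N(g)+N(g')$ and $N(g^{-1})=N(g)$.

If $b\in D_{\eta/2}$, then $xb\in X_{\alpha(x)}$, and $F(x)=F_{\alpha(x)}(xb)$ by (i). So (8) gives
$$N(b)\lesssim\Delta\qquad(b\in D_{\eta/2}).$$
There is $t_0>0$, independent of $R$, such that for $|t|\le t_0$ the set $D_{\eta/2}$ contains
$$a_t,\qquad\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_R\begin{pmatrix}1&0\\t&1\end{pmatrix}a_R^{-1}.$$
The first family gives $N(a_R)\lesssim R\Delta$. The third then gives $N\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)\lesssim R\Delta$. Taking products, we get $N\lesssim R\Delta$ on a fixed neighbourhood of the identity, and hence on any fixed compact subset of $G$.

Choose a compact set $Q\subset G$ with $xQ=X$ for all $x$, and put $c=\int_XF$. Then
$$\int_X|F-c|\le\iint_{X\times X}|F(y)-F(x)|\,dx\,dy\le\int_QN(g)\,dg\lesssim R\Delta.$$
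Together with (5) and (8), this gives
$$\sum_\alpha\iint_{X_\alpha\times X_{\bar\alpha}}|f(\gamma(x,y))-2c|\,dx\,dy\lesssim R\Delta.\tag{9}$$

### 3.5. From the integral to a sum over curves

Fix $\varepsilon'\in(0,\varepsilon/2)$ such that $a_t\in B_{\eta/4}$ for $|t|\le\varepsilon'$. Call $\gamma$ *very good* if $|\ell(\gamma)-2R|\le\varepsilon'$.

Let $x$ be tangent to a very good curve $\gamma$, and put $y=xa_R$ and $\alpha=\alpha(x)$. Then $ya_R=xa_{2R-\ell(\gamma)}\in xB_{\eta/4}$. So $xD_{\eta/4}\times yD_{\eta/4}$ lies in $X_\alpha\times X_{\bar\alpha}$. This product has volume $\gtrsim e^{-2R}$, and by (i) the function $\gamma(\cdot,\cdot)$ equals $\gamma$ on it.

By (9), the sum of $|f(\gamma)-2c|$ over very good curves is therefore $\lesssim Re^{2R}\Delta$. Since $f$ is odd, $2|f(\gamma)|\le|f(\gamma)-2c|+|f(\bar\gamma)-2c|$. Hence
$$\sum_{\gamma\text{ very good}}|f(\gamma)|\lesssim Re^{2R}\Delta.\tag{10}$$

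### 3.6. From very good curves to good curves

By Lemma 2(b), each good curve $\gamma$ is a cuff of $\gtrsim e^R$ pants $\Pi$ whose other cuffs $\gamma_1,\gamma_2$ are very good. For each of these, $W(\Pi)\ge w(\gamma)/4$ and
$$|f(\gamma)|\le|f(\partial\Pi)|+|f(\gamma_1)|+|f(\gamma_2)|.$$
Multiply by $W(\Pi)$ and sum over all these pairs $(\gamma,\Pi)$. Each $\Pi$ occurs at most three times. Using Lemma 2(a) and (10), we obtain
$$e^R\sum_\gamma w(\gamma)|f(\gamma)|\lesssim e^{3R}\Delta+\sum_{\gamma\text{ very good}}\mu_\gamma(Z_\gamma)\,|f(\gamma)|\lesssim R^2e^{3R}\Delta.$$
This proves Theorem B. ∎

## 4. Building the cover

An *$(R,\varepsilon)$-surface* is a closed connected hyperbolic surface with a pants decomposition in which every cuff satisfies two conditions:

* its length is within $\varepsilon$ of $2R$;
* a foot of the pants on its right lies a distance $\tau$ ahead of a foot of the pants on its left, where $|\tau-1|\le\varepsilon/R$.

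The *twist* $\tau$ does not depend on the orientation of the cuff.

**Proposition 4.** *For all large $R$, some finite cover of $S$ is an $(R,\varepsilon)$-surface.*

*Proof.* Good pants exist, by (4) and Lemma 3. Let $f$ be odd and take $\varphi$ from Theorem B. Since $\varphi(\partial\Pi)=0$,
$$\sum_\Pi W(\Pi)f(\partial\Pi)=\frac12\sum_\gamma\big(\mu_\gamma(Z_\gamma)-\mu_{\bar\gamma}(Z_{\bar\gamma})\big)\,(f-\varphi)(\gamma).$$
By Lemma 2(a), the difference of masses is $O(w(\gamma)e^{(1-q)R})$. So Theorem B gives
$$\Big|\sum_\Pi W(\Pi)f(\partial\Pi)\Big|\le\delta\sum_\Pi W(\Pi)|f(\partial\Pi)|,\qquad\delta=C'R^2e^{-qR},$$
with $C'>0$ independent of $R$ and $f$.

The functions $\Pi\mapsto f(\partial\Pi)$ form a subspace of $L^1(W)$, on the finite set of good pants. We have shown that integration has norm at most $\delta$ on this subspace. By Hahn–Banach, it is represented there by a function $\xi$ with $|\xi|\le\delta$. The weights $W'=(1-\xi)W$ then satisfy
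$$\sum_\Pi W'(\Pi)f(\partial\Pi)=0\qquad\text{for all odd }f.$$
Taking $f=1_\gamma-1_{\bar\gamma}$ shows that the two sides of each curve have equal total weight.

These are finitely many linear equations with integer coefficients, so their rational solutions are dense among the real ones. We may therefore take $W'$ rational, with $|W'/W-1|\le2\delta<1$. Let $n$ be a common denominator, and take $nW'(\Pi)$ copies of each good pants $\Pi$.

For each pair $\{\gamma,\bar\gamma\}$ of good curves, the cuffs mapping to $\gamma$ and those mapping to $\bar\gamma$ give two multisets of points in $Z_\gamma$, of equal size. Translate the second by $-1$. By Lemma 2(a), each multiset has
$$nm_\gamma\big(|I|+O(R\delta)\big)$$
points in every arc $I$. List both in order from a common origin. The $k$-th point of either list has position $k/(nm_\gamma)+O(R\delta)$. So matching the lists in order pairs points at distance $O(R^3e^{-qR})$, which is less than $\varepsilon/R$.

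Each matched pair of cuffs can therefore be glued, compatibly with the maps to $S$, with twist within $\varepsilon/R$ of $1$. The two pants lie on opposite sides of $\gamma$. So the result is a closed surface with a local isometry to $S$, and any component is the required cover. ∎

## 5. Comparison with a model

The following is a version of the criterion of [KM1], which we prove directly. All implied constants in this section are absolute.

**Proposition 5.** *Given $K>1$, if $\varepsilon$ is small enough and $R$ is large enough in terms of $\varepsilon$, then every $(R,\varepsilon)$-surface $Y$ has an orientation-preserving $K$-bi-Lipschitz diffeomorphism to an $(R,0)$-surface.*

*Proof.* We map each pants separately, bound the resulting discontinuities, and then smooth.

**One pair of pants.** On one side of a geodesic in $\mathbb H^2$, use coordinates $(t,z)$, where $t$ is the position of the nearest point on the geodesic and $z$ is the hyperbolic tangent of the distance to it. The metric is
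$$\frac{dt^2}{1-z^2}+\frac{dz^2}{(1-z^2)^2}.$$
For $b>0$ and $0<\zeta<1$, the region
$$Q(b,\zeta)=\{0\le t\le b,\ \ 0\le z\le\zeta\cosh t/\cosh b\}$$
is a geodesic quadrilateral with three right angles. Its fourth angle $\theta$, at $(b,\zeta)$, satisfies $\cot\theta=\zeta\tanh b/\sqrt{1-\zeta^2}$.

Write the half-lengths of the cuffs of a pants of $Y$ as $b_1+b_2$, $b_2+b_3$, $b_3+b_1$. Then $|b_i-R/2|\le\varepsilon$. There is a unique $\zeta$ for which the fourth angles of the three $Q(b_i,\zeta)$ sum to $\pi$, and $\zeta\to\frac12$ uniformly as $R\to\infty$.

Double each $Q(b_i,\zeta)$ along its top edge, and fit the three doubles together around the fourth vertex. The result is a right-angled hexagon with alternate sides $b_i+b_j$, which is half of the pants. So the pants is tiled by twelve quadrilaterals. The four that adjoin a given seam form a convex polygon running between two cuffs, which we call a *strip*. On a strip, $t$ extends to a signed $1$-Lipschitz coordinate that vanishes on the seam.

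The *perfect* pants, with all cuffs of length $2R$, is tiled in this way by copies of one quadrilateral $Q(R/2,\zeta_0)$. Let $T:[0,b_i]\to[0,R/2]$ be the homeomorphism that is the identity on $[0,R/2-1]$ and affine on the rest. Map $Q(b_i,\zeta)$ to $Q(R/2,\zeta_0)$ by
$$(t,z)\mapsto(T(t),\lambda(t)z),\qquad\lambda(t)=\frac{\zeta_0\cosh T(t)\,\cosh b_i}{\zeta\cosh t\,\cosh(R/2)}.$$
For large $R$, the quantities $T'-1$, $\lambda-1$ and $\lambda'$ are $O(\varepsilon)$, and $z\le0.6$. So these maps are $(1+O(\varepsilon))$-bi-Lipschitz. They agree on common edges and give a map onto the perfect pants. On the boundary, this map preserves arclength within distance $R/2-1$ of each foot.

**The jumps.** Glue perfect pants in the pattern of $Y$, changing each twist to exactly $1$. This gives an $(R,0)$-surface $Y_0$.

A point on a cuff of $Y$ has two images in $Y_0$, one from each side. They differ by a slide along the cuff, which we call the *jump*. Every jump is $O(\varepsilon)$. At points within $R/2-3$ of a foot, the jump is $|\tau-1|\le\varepsilon/R$.

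Undoing the slides in thin collars would give an orientation-preserving homeomorphism $Y\to Y_0$. So the maps on the pants lift to a map $E:\mathbb H^2\to\mathbb H^2$ that is equivariant for the induced isomorphism of fundamental groups and is continuous apart from these jumps. On each cuff we use the map from one chosen side, so that $E$ is a bijection.

We claim that *the jumps along a geodesic segment of length at most $e^{-12}$, transverse to the cuffs, have sum $O(\varepsilon)$.* This is clear if the segment meets the cuffs at most once.

Otherwise, consider a subsegment between consecutive crossings. The top edges of the quadrilaterals cut the pants into three collars, and within a collar a geodesic leaving the cuff moves steadily away from it. So the subsegment meets a top edge, at a point where $z\le e^{-12}$. On the part of a top edge with $|t|\ge R/2-10$ we have $z\ge\zeta e^{-11}>e^{-12}$. Hence the subsegment crosses a single strip from one side to the other, with $|t|<R/2-9$ throughout. In particular, every jump along the segment is at most $\varepsilon/R$.

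Orient each cuff crossed so that the segment passes from its left to its right, and orient the coordinates $t$ accordingly. On passing from one strip to the next, $t$ changes by $-\tau$ modulo the half-length of the cuff. Since $|t|<R/2-9$ on both sides, the change is exactly $-\tau$. Inside the strips, $t$ varies by at most $e^{-12}$ in total. So there are at most $2R$ crossings, and the claim follows.

By subdividing segments, we get
$$\operatorname{dist}(Ep,Ep')\le\operatorname{dist}(p,p')+O(\varepsilon)\qquad\text{whenever }\operatorname{dist}(p,p')\le5.$$
The same argument applies to $E^{-1}$. So on every ball of radius $2$, the map $E$ changes distances by $O(\varepsilon)$. By compactness, it is uniformly within $o(1)$ of an isometry of $\mathbb H^2$ on that ball. Here $o(1)\to0$ as $\varepsilon\to0$, independently of $R$, $Y$ and the ball.

**Smoothing.** View $\mathbb H^2$ as the hyperboloid in $\mathbb R^{2,1}$. Fix a smooth function $\kappa\ge0$ on $[0,\infty)$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. Let $E^*(p)$ be the radial projection to the hyperboloid of
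$$\int_{\mathbb H^2}\kappa(\operatorname{dist}(p,p'))\,E(p')\,dp'.$$
The operation $E\mapsto E^*$ commutes with composition by isometries on either side. By rotational symmetry, it fixes every isometry.

Derivatives in $p$ fall on $\kappa$. So $E^*$ is smooth and equivariant, and its derivative is everywhere within $o(1)$ of a linear isometry. By completeness, $E^*$ is a covering map of $\mathbb H^2$, hence a diffeomorphism. For small $\varepsilon$ it descends to a $K$-bi-Lipschitz diffeomorphism $Y\to Y_0$. This map is homotopic to the homeomorphism above, so it preserves orientation. ∎

### Proof of Theorem A

The quotient of the perfect pants by its six orientation-preserving isometries is a disc with cone points of orders $2$ and $3$. Its boundary is $\mathbb R/R\mathbb Z$, with all feet mapping to $0$. Fold this boundary by $t\mapsto1-t$ to obtain a closed hyperbolic orbifold $O_R$.

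In an $(R,0)$-surface, the boundary coordinates on the two sides of each cuff are related by $t\mapsto1-t$. So every $(R,0)$-surface is a finite cover of $O_R$. Any two of them therefore have a common finite cover.

Choose $\varepsilon$ from Proposition 5 for the constant $\sqrt K$, and take $R$ large enough for both $S$ and $S'$. By Propositions 4 and 5, there are finite covers $Y\to S$ and $Y'\to S'$ with orientation-preserving $\sqrt K$-bi-Lipschitz diffeomorphisms to $(R,0)$-surfaces $Y_0$ and $Y_0'$. Pull back a common finite cover of $Y_0$ and $Y_0'$ to $Y$ and to $Y'$. Composing one lifted diffeomorphism with the inverse of the other proves the theorem. ∎
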